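\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}{Definition}

\title{Compact embedded constant mean curvature hypersurfaces in a homogeneous $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a homogeneous metric on $\R^4$ for which Alexandrov's theorem fails: it admits compact embedded constant mean curvature hypersurfaces with arbitrarily large first Betti number. The same holds on $\R^n$ for every $n\ge4$.
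\end{abstract}

\section{Introduction}

In 1956, A.~D.~Alexandrov \cite{Al} showed that round spheres are the only compact connected embedded hypersurfaces with constant mean curvature (cmc) in $\R^n$ and $\H^n$. His reflection method was applied to $\H^2\times\R$ by W.-T.~Hsiang and W.-Y.~Hsiang \cite{HH}. It also shows that such surfaces are topological spheres in $\mathrm{Sol}_3$ (see \cite{DM}).

Most homogeneous spaces have no reflections, and this leaves the \emph{Alexandrov problem}: in a homogeneous manifold diffeomorphic to $\R^n$, is every compact connected embedded cmc hypersurface a topological sphere? For $n=3$, a positive answer was conjectured by W.~Meeks and J.~P\'erez \cite{MP}, and by I.~Fern\'andez and P.~Mira \cite{FM} for $\mathrm{Nil}_3$ and $\widetilde{\mathrm{PSL}}_2(\R)$. J.~Espinar and P.~Mira \cite{EM} have recently obtained it for weakly stable surfaces in $\mathrm{Nil}_3$. On the negative side, J.~Liu and X.~Ma \cite{LM} found embedded cmc tori in hemispheres of some Berger spheres, but a hemisphere is not homogeneous. We know of no published embedded counterexample in a homogeneous $\R^n$.

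Our main result (Theorem~\ref{th:main}) is that the answer is negative already in dimension four. Consider on $\R^4$ the homogeneous metric
\begin{equation}\label{eq:metric}
dx^2+dy^2+dt^2+\Big(dz+\tfrac12(x\,dy-y\,dx)+b(\cos t\,dx+\sin t\,dy)\Big)^2 .
\end{equation}

\begin{quote}
\textbf{Theorem.} If $b>2\sqrt2$, the metric \eqref{eq:metric} admits compact embedded cmc hypersurfaces diffeomorphic to connected sums of arbitrarily many copies of $\S^1\times\S^2$.
\end{quote}

Products with Euclidean spaces then answer the question for all $n\ge4$. The paper does not decide the case $n=3$.

The hypersurfaces consist of small spheres joined by catenoidal necks along a graph. Such constructions go back to N.~Kapouleas \cite{Ka}; see also C.~Breiner and N.~Kapouleas \cite{BK} and, for chains of spheres along geodesics, A.~Butscher and R.~Mazzeo \cite{BM}. By the flux formula of N.~Korevaar, R.~Kusner and B.~Solomon \cite{KKS}, the graph has to be in equilibrium, and an embedded neck always pulls. In $\R^n$ no finite graph can be in equilibrium under tension alone, because the dilation field lengthens all its edges.

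The first step of the proof removes this obstruction. We show that, for the metric \eqref{eq:metric}, a vector field that shortens no geodesic segment is a Killing field. By duality there is a finite graph in equilibrium under tension.

This argument gives no control on the angles of the graph, while equal spheres placed along it overlap when two edges meet at less than $60^\circ$. So the second step replaces the graph by an embedded trivalent one whose angles all exceed $60^\circ$. To do so we split each edge into many strands and reassemble the strands near the vertices. The last step is the gluing.

Section~\ref{sec:prev} collects known facts about fluxes, frameworks and small cmc spheres, and Section~\ref{sec:space} describes the ambient space. In Section~\ref{sec:main} we state four propositions and deduce the theorem from them. Sections~\ref{sec:exp} to \ref{sec:glue} prove them in turn.

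Throughout, $G$ is a connected Lie group of dimension $n=m+1\ge4$ with a left invariant metric, identity $o$ and distance $d$. The mean curvature is the average of the principal curvatures, and it is positive on small spheres.

\section{Previous results}\label{sec:prev}

\subsection{Momentum and flux}

Let $\kk$ be the space of right invariant vector fields on $G$. They are Killing fields, and evaluation at any point $p$ is an isomorphism $\kk\to T_pG$. The \emph{momentum} of $\xi\in T_pG$ is the linear form $Y\mapsto\la\xi,Y(p)\ra$ on $\kk$. For $\mu\in\kk^*\setminus\{0\}$, let $\xi_\mu(p)$ be the vector at $p$ with momentum $\mu$, and put $V_\mu=\xi_\mu/|\xi_\mu|$. The velocity of a geodesic has constant momentum. So the integral curves of $V_\mu$ are geodesics, and $|\xi_\mu|$ is constant along them.

Let $\Sigma$ and $Q$ be compact hypersurfaces with the same boundary which together bound a chain. Let $N$ be their outward normal and $\nu$ the outward conormal of $\Sigma$. For a constant $H$ and $Y\in\kk$, the divergence theorem gives (see \cite{KKS})
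\begin{equation}\label{eq:flux}
m\int_\Sigma(H-H_\Sigma)\la Y,N\ra=\int_{\partial\Sigma}\la Y,\nu\ra-mH\int_Q\la Y,N\ra .
\end{equation}
The contribution of a boundary component to the right-hand side is an element of $\kk^*$, called its \emph{flux}.

\subsection{Frameworks}

Fix $\rho_0>0$ smaller than the convexity radius of $G$. If $0<d(p,q)<\rho_0$, let $u_{pq}\in T_pG$ be the unit vector pointing to $q$. When $p$ and $q$ move with velocities $X(p)$ and $X(q)$, their distance has derivative
$$
s_{pq}(X)=-\la X(p),u_{pq}\ra-\la X(q),u_{qp}\ra .
$$

A \emph{framework} is a finite graph whose vertices are placed in $G$, with adjacent vertices at a distance in $(0,\rho_0)$. Nonadjacent vertices may coincide. A \emph{motion} $X$ gives a tangent vector at each vertex, and it is \emph{trivial} if it comes from an element of $\kk$. The framework is \emph{rigid} if every motion with $s_{pq}(X)=0$ on all edges is trivial. It is \emph{taut} if every motion with $s_{pq}(X)\ge0$ on all edges is trivial.

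Given weights $w_{pq}=w_{qp}$ on the edges, the \emph{forces} at a vertex $p$ are the vectors $w_{pq}u_{pq}$, and their sum is the \emph{load} at $p$. The loads always have total momentum zero. The weights form a \emph{stress} if all the loads vanish. The next lemma belongs to the theory of tensegrities of B.~Roth and W.~Whiteley \cite{RW}.

\begin{lem}\label{lem:frame}
\begin{enumerate}
\item A taut framework is rigid and has a positive stress.
\item On a rigid framework, any system of loads with total momentum zero and size $\eta$ is produced by weights of size at most $C\eta$. Rigidity and the constant $C$ persist under small displacements of the vertices.
\end{enumerate}
\end{lem}

\begin{proof}
Up to sign, the map from weights to loads is the adjoint of $X\mapsto(s_{pq}(X))$. This gives the second item. The first is Stiemke's alternative: a subspace that meets the closed positive orthant only at $0$ is orthogonal to a positive vector.
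\end{proof}

\subsection{Small cmc spheres}

The following is the homogeneous case of a construction of R.~Ye \cite{Ye}.

\begin{lem}\label{lem:sphere}
For small $r>0$ there is a strictly convex sphere $S_r$ around $o$ with mean curvature $1/r$. In normal coordinates, $r^{-1}S_r$ depends smoothly on $r\geq0$ and is the unit sphere for $r=0$. The Jacobi fields of $S_r$ are the functions $\la Y,N\ra$, $Y\in\kk$.
\end{lem}

\begin{proof}
After rescaling by $1/r$, the metric and the fields of $\kk$ depend smoothly on $r$. At $r=0$ they are the Euclidean metric and the constant fields. The implicit function theorem gives a graph over the unit sphere, orthogonal to the first spherical harmonics, with mean curvature $1+\la Y,N\ra$ for some $Y\in\kk$. Formula \eqref{eq:flux} forces $Y=0$. The space of Jacobi fields has dimension at most $n$ by semicontinuity, and $\kk$ provides $n$ independent ones.
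\end{proof}

Given $q\in G$ and $\mu\ne0$, there is then a unique $g_r^\pm(q,\mu)\in G$ such that $g_r^\pm(q,\mu)S_r$ passes through $q$ with outward normal $\mp V_\mu(q)$. These maps are smooth up to $r=0$, and in any chart
\begin{equation}\label{eq:centers}
g_r^\pm(q,\mu)=q\pm rV_\mu(q)+O(r^2).
\end{equation}

\section{The ambient space}\label{sec:space}

Fix $b>0$. Write $\zeta=x+iy$ and write the metric \eqref{eq:metric} as $ds^2=|d\zeta|^2+dt^2+\omega^2$. The maps
$$
\tau_{a,c}(\zeta,t,z)=\big(\zeta+a,\,t,\,z+c-\tfrac12\operatorname{Im}(\bar a\zeta)\big),\qquad a\in\C,\ c\in\R,
$$
and the screw motions $(\zeta,t,z)\mapsto(e^{is}\zeta,t+s,z)$ are isometries. They generate a solvable group, the oscillator group, which acts simply transitively. So $(\R^4,ds^2)$ is a Lie group $G_b$ with a left invariant metric and identity $o=0$. The translations $\tau_{0,c}$ are central and are generated by $Z=\partial_z$.

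Forgetting $z$ is a Riemannian submersion onto Euclidean $\R^3$, and
$$
d\omega=\iota_B(dx\wedge dy\wedge dt),\qquad B=(-b\cos t,-b\sin t,1).
$$
The field $B$ has constant length, and $\curl B=b(\cos t,\sin t,0)$. Since $\la B,\curl B\ra\neq0$, the planes $B^\perp$ form a contact distribution. Along a geodesic $\gamma$ the number $\omega(\gamma')$ is constant, and the velocity $v$ of its projection satisfies
\begin{equation}\label{eq:lorentz}
v'=\omega(\gamma')\,B\times v .
\end{equation}

Let $E_1,E_2,E_3$ be the horizontal lifts of $(\cos t,\sin t,0)$, $(-\sin t,\cos t,0)$ and $(0,0,1)$. With $Z$ they form a left invariant orthonormal frame, and
\begin{equation}\label{eq:brackets}
[E_1,E_2]=-Z,\qquad [E_3,E_1]=E_2,\qquad [E_3,E_2]=-E_1-bZ .
\end{equation}

\begin{lem}\label{lem:killing}
Every Killing field of $G_b$ belongs to $\kk$.
\end{lem}

\begin{proof}
For horizontal $v$, O'Neill's formulas give $\mathrm{Ric}(v,v)=-\frac12|B\times v|^2$ and $|\mathrm{Ric}(v,Z)|=\frac12|\la\curl B,v\ra|$. So $E_2$ is an eigenvector with eigenvalue $-|B|^2/2$. On the plane spanned by $B$ and $B\times E_2$ the Ricci form is diagonal, with eigenvalues $0$ and $-|B|^2/2$, and both vectors pair nontrivially with $Z$. The three eigenvalues on $E_2^\perp$ therefore strictly interlace these two numbers. Hence the Ricci tensor has simple eigenvalues and the isotropy group is finite.
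\end{proof}

The size of $b$ matters only in the next lemma.

\begin{lem}\label{lem:deriv}
If $b>2\sqrt2$, a derivation $D$ of the Lie algebra of $G_b$ with $D+D^*\ge0$ is zero.
\end{lem}

\begin{proof}
A derivation of a solvable Lie algebra takes values in the nilradical, which is $E_3^\perp$ here. So $\la DE_3,E_3\ra=0$, and $D+D^*\ge0$ gives $DE_3=0$. Thus $D$ commutes with $\mathrm{ad}\,E_3$. The image of $\mathrm{ad}\,E_3$ is spanned by $E_1'=E_1+bZ$ and $E_2$, and \eqref{eq:brackets} gives
$$
DE_1'=\alpha E_1'+\beta E_2,\qquad DE_2=\alpha E_2-\beta E_1',\qquad DZ=2\alpha Z
$$
for some $\alpha,\beta$. In the basis $(E_1,E_2,Z)$,
$$
D+D^*=\begin{pmatrix}2\alpha&0&-\alpha b\\0&2\alpha&-\beta b\\-\alpha b&-\beta b&4\alpha\end{pmatrix}.
$$
This matrix is nonnegative only if $(\alpha^2+\beta^2)b^2\le8\alpha^2$. So $\alpha=\beta=0$.
\end{proof}

\section{Nets, packings and the main result}\label{sec:main}

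\subsection{Nets}

Our starting point is the following proposition.

\begin{prop}\label{prop:taut}
If $b>2\sqrt2$, there is a taut framework in $G_b$ with more than one vertex.
\end{prop}

To place spheres along a graph we need more.

\begin{defn}
A \emph{net} is a connected trivalent framework with a positive stress $w$, whose geodesic edges form an embedded graph. It is \emph{wide} if all the angles between adjacent edges exceed $60^\circ$.
\end{defn}

The vertices of a net form a critical point of $\ell_w=\sum w_{pq}\,d(p,q)$. We distinguish one vertex, and we call the net \emph{stable} if the Hessian of $\ell_w$ is positive definite on the motions that vanish at this vertex and satisfy $s_{pq}=0$ on all edges. This is the prestress stability of R.~Connelly and W.~Whiteley \cite{CW}.

\begin{prop}\label{prop:net}
If $G$ contains a taut framework with more than one vertex, it contains wide stable nets with arbitrarily many vertices.
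\end{prop}

\subsection{Balanced packings}

Consider a finite connected oriented graph. Its vertices $i$ will label spheres $g_iS_r$ and its edges $c$ will label their contacts. Fix a vertex $i_0$, the element $g_{i_0}$, an edge $c_0$ and a field $Y_0\in\kk$. For the unknowns
$$
\mathbf x=\big(r,\ (g_i)_{i\ne i_0},\ (q_c,\mu_c)_c\big),\qquad g_i,q_c\in G,\quad\mu_c\in\kk^*\setminus\{0\},
$$
we consider the square system
\begin{align}
&g_i=g_r^-(q_c,\mu_c),\quad g_j=g_r^+(q_c,\mu_c)&&\text{if $c$ goes from $i$ to $j$},\label{eq:P1}\\
&\textstyle\sum_{c\ni i}\pm\mu_c=0&&\text{for } i\ne i_0,\label{eq:P2}\\
&\mu_{c_0}(Y_0)=1.\label{eq:P3}
\end{align}
The sign in \eqref{eq:P2} is $+$ for the edges that leave $i$. Summing over $i$ shows that \eqref{eq:P2} holds at $i_0$ too.

A \emph{balanced packing} is a solution for which the closed balls bounded by the spheres $g_iS_r$ are disjoint, apart from the contacts $q_c$. It is \emph{nondegenerate} if the linearized system is invertible.

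\begin{prop}\label{prop:pack}
If $G$ contains a wide stable net, it contains nondegenerate balanced packings with arbitrarily small $r$ whose graphs are subdivisions of the net.
\end{prop}

\begin{prop}\label{prop:glue}
Given a nondegenerate balanced packing with $r$ small, there are compact embedded cmc hypersurfaces with mean curvature arbitrarily close to $1/r$, diffeomorphic to the connected sum of the spheres along all their contacts.
\end{prop}

\subsection{The main theorem}

\begin{thm}\label{th:main}
Let $b>2\sqrt2$ and $n\ge4$. For infinitely many $k$, the homogeneous manifold $G_b\times\R^{n-4}$ contains compact embedded cmc hypersurfaces diffeomorphic to the connected sum of $k$ copies of $\S^1\times\S^{n-2}$. For each of these $k$, their mean curvature can be taken arbitrarily large.
\end{thm}

\begin{proof}
By Propositions~\ref{prop:taut} and \ref{prop:net}, $G_b$ contains wide stable nets with an arbitrarily large number $v$ of vertices. Such a net has first Betti number $k=v/2+1$.

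View it in $G_b\times\{0\}$. A motion with Euclidean components $\eta_p$ adds to the Hessian of $\ell_w$ the term $\sum w_{pq}|\eta_p-\eta_q|^2/d(p,q)$. So the net remains stable in the product. Propositions~\ref{prop:pack} and \ref{prop:glue} give cmc hypersurfaces diffeomorphic to the boundary of a regular neighborhood of the net, and this is the stated connected sum.
\end{proof}

Tautness persists under small changes of the metric. So the conclusion for $n=4$ holds for an open set of left invariant metrics on the oscillator group.

\section{Expanding vector fields}\label{sec:exp}

In this section $G=G_b$ with $b>2\sqrt2$, and we prove Proposition~\ref{prop:taut}. A vector field $X$ on a subset of $G$, with no regularity assumed, is \emph{expanding} if $s_{pq}(X)\ge0$ whenever $0<d(p,q)<\rho_0$. A smooth field on $G$ is expanding exactly when $\Lie_Xds^2\ge0$. The duality between such motions and stresses is the one used by R.~Connelly, E.~Demaine and G.~Rote \cite{CDR} in the plane.

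\subsection{A Harnack inequality}

We say that a finite set $Q$ \emph{pins} $p$ if its points are at distances in $(0,\rho_0)$ from $p$ and the vectors $u_{pq}$, $q\in Q$, positively span $T_pG$. It then pins all points near $p$. If $X$ is expanding on $Q\cup\{p\}$, we have $\la X(p),u_{pq}\ra\le|X(q)|$, and so
\begin{equation}\label{eq:pin}
|X(p)|\le C\max_Q|X|,
\end{equation}
with $C$ locally uniform in $p$.

\begin{lem}\label{lem:harnack}
There is a finite set $P_0\ni o$ from which every point of $G$ is reached by finitely many successive pinnings.
\end{lem}

\begin{proof}
Call an open set \emph{convex} if it contains every geodesic segment shorter than $\rho_0$ whose ends it contains. An interior point of such a segment is pinned by points close to the ends. So the interior of the set reached from any $P_0$ is convex. Moreover, any compact set lies in this interior for a suitable finite $P_0$. It is thus enough to find a compact set that lies in no convex open set other than $G$.

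Let $c_R$ be the circle $\{|\zeta|=R,\ t=z=0\}$. Suppose that for every $R$ its closed $1$-neighborhood lies in a convex open set $U_R\ne G$. By continuity, some left translate of $c_R$ is at distance exactly $1$ from $G\setminus U_R$. Translate both sets so that this distance is attained at the point $o$ of the curve. The curve becomes
$$
\varphi\mapsto\big(a(e^{i\varphi}-1),\,0,\,\tfrac12R^2\sin\varphi\big),\qquad|a|=R .
$$
Taking $\varphi=2s/R^2$, we see that it accumulates on the whole $z$-axis as $R\to\infty$. Along a subsequence, the sets $G\setminus U_R$ converge locally to a nonempty closed set. Its complement $U$ is convex and contains the open $1$-neighborhood of the $z$-axis. The interior of $\bigcap_c\tau_{0,c}U$ is then convex, and it is the preimage of an open set $V\subset\R^3$ with $\emptyset\ne V\ne\R^3$.

Suppose that a ball in $V$ touches $\partial V$ at $p$, with inner normal $\vec n$. We claim that $\vec n$ is parallel to $B(p)$. If not, choose $v\perp\vec n$ with $\la B\times v,\vec n\ra>0$, and consider the geodesic above $p$ with velocity $Z+\eps v$. By \eqref{eq:lorentz}, its projection has speed of order $\eps$ and inward acceleration of order $\eps$. For small $\eps>0$ it is therefore inside the ball at all small nonzero times. Convexity gives $p\in V$, which is false.

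We finish with an argument of J.-M.~Bony \cite{Bo}. Let $f$ be the distance to $\R^3\setminus V$. By the claim, the direction from a point of $V$ to any nearest boundary point is parallel to $B$ up to an error $O(f)$. So $f'\ge-Cf$ along unit speed curves tangent to $B^\perp$, and these curves cannot leave $V$. But they join any two points, since $B^\perp$ is a contact distribution. This is a contradiction.
\end{proof}

\subsection{A Liouville theorem}

\begin{prop}\label{prop:liouville}
Every expanding vector field on $G_b$ belongs to $\kk$.
\end{prop}

The proof uses fixed rays of a cone, as in the study of positive harmonic functions on nilpotent groups by G.~Margulis \cite{Ma} and by J.-P.~Conze and Y.~Guivarc'h \cite{CG}.

\begin{proof}
Let $\cC$ be the cone of expanding fields modulo $\kk$, and suppose that $\cC\neq\{0\}$. We represent each class by the field that vanishes at $o$, and we use the topology of pointwise convergence. Put $\|X\|=\max_{P_0}|X|$. By Lemma~\ref{lem:harnack} and \eqref{eq:pin}, $|X(p)|\le C_p\|X\|$. So $\{\|X\|\le1\}$ is compact. Left translations act on $\cC$ by continuous linear maps, and $\|g_*X\|\le C_g\|X\|$.

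If all the numbers $s_{pq}(X)$ vanish, $X(p)$ is determined smoothly by the values of $X$ at four suitable nearby points. Then $X$ is a Killing field, and its class is zero by Lemma~\ref{lem:killing}. By compactness, some finite sum $\ell$ of functionals $s_{pq}$ is therefore positive on $\cC\setminus\{0\}$. The set $\{\ell=1\}$ is compact and convex.

An expanding field is locally bounded by \eqref{eq:pin}. In a chart, its covariant components plus a large multiple of the identity form a monotone map, so the field is continuous almost everywhere. For a smooth bump function $\phi\ge0$ we may thus form $\int\phi(g)\,g_*X\,dg$. This \emph{smoothing} of $X$ is smooth and expanding. Applying $\ell$ shows that its class is nonzero when the class of $X$ is.

Let $\cC_0$ be the closed invariant subcone of classes fixed by all the $\tau_{0,c}$.

\begin{claim}
The cone $\cC_0$ is not $\{0\}$.
\end{claim}

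\begin{proof}[Proof of the claim]
Let $\tau=\tau_{0,1}$. The Schauder--Tychonoff theorem, applied to $X\mapsto\tau_*X/\ell(\tau_*X)$, gives a nonzero class with $\tau_*X=\lambda X$, $\lambda>0$. Now $\tau^{\pm j^2}$ is a commutator of $\tau_{1,0}^{\,j}$ and $\tau_{i,0}^{\,j}$. So $\lambda^{\pm j^2}\le C^{4j}$ for all $j\ge1$, and $\lambda=1$. Smooth $X$ and average it over $\tau_{0,c}$, $0\le c\le1$.
\end{proof}

For $X\in\cC_0$, the map $c\mapsto X-(\tau_{0,c})_*X\in\kk$ is additive, because the center acts trivially on $\kk$. It is locally bounded, so it equals $cY(X)$ for some $Y(X)\in\kk$. The map $Y$ is linear and continuous on $\cC_0$, and $Y(g_*X)=g_*Y(X)$.

\begin{claim}\label{cl:inj}
If $X\in\cC_0$ and $Y(X)=0$, then $X=0$.
\end{claim}

\begin{proof}[Proof of the claim]
After smoothing, $X$ is a smooth field that commutes with $Z$. Let $W$ be its projection to $\R^3$. The nonnegative form $\Lie_Xds^2$ vanishes on $(Z,Z)$, so $Z$ lies in its kernel. This says that $\Lie_X\omega=0$. Hence $\Lie_Xds^2$ is the pullback of the Euclidean strain $S=\nabla W+\nabla W^*\ge0$.

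We also have $\Lie_Wd\omega=0$, that is, $[W,B]+(\Div W)B=0$. Take the scalar product with $B$. As $|B|$ is constant, we find that $S$ has zero trace on $B^\perp$. So $S=f\,B\otimes B$ for some function $f$.

Fix a point and choose Cartesian coordinates such that, at this point, $\partial_1=(-\sin t,\cos t,0)$ and $\partial_2\perp B$. There $B_1=B_2=0$, $\partial_1B=0$ and $\partial_2B_1\ne0$. The Saint-Venant relation
$$
\partial_1^2S_{22}+\partial_2^2S_{11}-2\partial_1\partial_2S_{12}=0
$$
reduces to $2f(\partial_2B_1)^2=0$. So $S=0$ and $X$ is a Killing field.
\end{proof}

By Claim~\ref{cl:inj} and compactness, $\|X\|\le C|Y(X)|$ on $\cC_0$. Take $X\in\cC_0\setminus\{0\}$. We can arrange that $Y(X)$ is a nonzero multiple of $Z$. Indeed, if it is not, \eqref{eq:brackets} shows that for a suitable $a\in\C$ the field $(\tau_{ja,0})_*Y(X)$ is a polynomial in $j$ of degree $e\in\{1,2\}$ with leading coefficient in $\R Z$. We then replace $X$ by a cluster point of $j^{-e}(\tau_{ja,0})_*X$.

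The set of classes $X'\in\cC_0$ with $Y(X')=Y(X)$ is now compact, convex and $G$-invariant, and it does not contain $0$. Since $G$ is solvable, the Markov--Kakutani theorem, applied along the derived series, gives a fixed class $X'$. This field differs from a multiple of its smoothing by an element of $\kk$. So it is smooth and $[\kk,X']\subset\kk$. As $X'(o)=0$, the endomorphism $D=\nabla X'(o)$ represents the derivation $Y\mapsto[Y,X']$ of $\kk$. It is thus a derivation of the Lie algebra, and $D+D^*\ge0$. Lemma~\ref{lem:deriv} gives $D=0$. Then $X'$ is left invariant and vanishes at $o$, so $X'=0$. This contradiction proves the proposition.
\end{proof}

\subsection{The taut framework}

\begin{proof}[Proof of Proposition~\ref{prop:taut}]
For each $p\in G$, fix a finite set $P_p\supset P_0\cup\{p\}$ within which all its points are reached from $P_0$ by pinnings. Let $P$ be a finite union of such sets, and join all pairs of points of $P$ at distance less than $\rho_0$. If this framework is not taut, it has a nonzero expanding motion $X_P$ with $X_P(o)=0$. By \eqref{eq:pin} we can normalize it by $\max_{P_0}|X_P|=1$, and then $|X_P(p)|\le C_p$ as soon as $P\supset P_p$.

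If no $P$ gave a taut framework, a subnet of $(X_P)$ would converge pointwise to an expanding field $X$ on $G$ with $X(o)=0$ and $\|X\|=1$. This is excluded by Proposition~\ref{prop:liouville}.
\end{proof}

\section{The construction of a wide net}\label{sec:net}

Here we prove Proposition~\ref{prop:net}.

\subsection{Trees of forces}

Consider a finite family of vectors with sum zero in a Euclidean space. A \emph{tree} for this family is a trivalent tree whose leaves are labelled by the vectors. The \emph{force} of an oriented edge is the sum of the labels it points towards. So the three forces that leave a node add up to zero. The tree is \emph{wide} if, at each node, they are nonzero and their angles exceed $60^\circ$. This is an open condition on the family.

When all forces are nonzero, we can \emph{draw} the tree. We choose lengths for the inner edges, give each edge the direction of its force, and draw the leaves as rays.

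A \emph{branch with resultant $T$} is a wide tree with a marked leaf labelled $-T$. We say that it is made of the other labels. A single vector also counts as a branch. Two branches with resultants $T_1$ and $T_2$ can be joined into one with resultant $T_1+T_2$ provided that
\begin{equation}\label{eq:join}
60^\circ<\angle(T_1,T_2)<180^\circ\quad\text{and}\quad\angle(T_i,T_1+T_2)<120^\circ\ \ (i=1,2).
\end{equation}
This holds whenever $60^\circ<\angle(T_1,T_2)<120^\circ$. We then call $T_1$ and $T_2$ \emph{transverse}.

The next lemma widens a triple of forces by taking many copies of it.

\begin{lem}\label{lem:wide}
Let $f_1+f_2+f_3=0$, where the $f_j$ span a plane and no two make an angle of exactly $60^\circ$. There is a finite list of numbers in $(0,1]$ with the following property. For every finite list $(t_i)$ in $(0,1]$ that contains it, the family $(t_if_j)_{i,j}$ has a wide tree. Moreover, any nonzero vector of the ambient space makes an angle in $[67.5^\circ,112.5^\circ]$ with some force of this tree.
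\end{lem}

\begin{proof}
We first show that every nonzero vector of the plane is the resultant of a branch made of positive multiples of the $f_j$. The three directions $f_j$ cut the circle into arcs shorter than $180^\circ$. By \eqref{eq:join}, we can bisect any arc longer than $60^\circ$. So we reach finitely many directions that leave no gap longer than $60^\circ$. Any direction then has one of them at an angle in $(30^\circ,90^\circ]$ on its left and one at an angle in $[30^\circ,90^\circ)$ on its right, and \eqref{eq:join} applies once more.

Next we make the resultant long while the labels stay short. A vector $T$ is the sum of two orthogonal vectors of length $|T|/\sqrt2$. Repeat this decomposition $h\geq2$ times. Only eight directions occur, and we finish with a fixed branch for each of them. We obtain a branch made of vectors $sf_j$ with $s\le C2^{-h/2}|T|$. So, in any direction, there are arbitrarily long resultants of branches made of vectors $sf_j$ with $s\le1$. These branches have forces along four lines spaced by $45^\circ$, which will give the last assertion.

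Suppose that two of the vectors, say $f_1$ and $f_2$, make an angle less than $60^\circ$. A direction orthogonal to their bisector is transverse to all three $f_j$. Build branches with long resultants $T$ and $-T$ in this direction, and take as list all the coefficients $s$ used, with repetitions. For any larger list, the unused vectors $t_if_j$ add up to zero. By Steinitz's lemma \cite{GS}, they can be ordered so that their partial sums have length at most $2\max|f_j|$. Join them to the first branch in this order. Since $T$ is long, the running resultant stays transverse to all the $f_j$. It ends at $T$, and we connect the two marked leaves.

Suppose now that all three angles exceed $60^\circ$. Then $-sf_j$ is the resultant of a branch made of the other two vectors $sf_l$. Build a branch with a long resultant $T\perp f_1$, and take its coefficients as the list. Replacing each label $sf_j$ by the branch with resultant $-sf_j$ gives a branch with resultant $-T$. The two branches together use the whole triple $(sf_j)_j$ for each $s$ of the list. For each further $t_i$, join to the first branch the vector $t_if_1$ and then the branch made of $t_if_2$ and $t_if_3$. We conclude as before.
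\end{proof}

\subsection{A framework with wide trees}

\begin{lem}\label{lem:prepared}
If $G$ contains a taut framework with more than one vertex, it contains rigid frameworks with a positive stress and arbitrarily many vertices such that:
\begin{enumerate}
\item the forces at each vertex have a wide tree;
\item the geodesic edges form an embedded graph;
\item for any partition of the forces at a vertex into four nonempty classes, the four sums span a space of dimension three.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma$ be the taut framework, with a positive stress. At each vertex $p$ the forces positively span $T_pG$, since otherwise moving $p$ alone would give an expanding motion. Double each edge and split its weight into two positive parts.

\begin{claim}
For almost all splittings, the forces at each vertex have a tree whose nodes all satisfy the hypothesis of Lemma~\ref{lem:wide}.
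\end{claim}

\begin{proof}[Proof of the claim]
Choose two nonparallel forces $f_1,f_2$ of $\Gamma$ at the vertex, at an angle of at least $90^\circ$. Write their splittings as $f_j=f_j'+f_j''$. Take the tree whose nodes form a path, with $f_1',f_2'$ at one end, $f_1'',f_2''$ at the other end, and one of the remaining forces at each intermediate node. The two end nodes are suitable for almost all splittings of $f_1,f_2$.

An intermediate node has forces $S$, $f$, $-S-f$. When these two splittings vary, $f$ is fixed and $S$ fills an open subset of an affine plane. The unsuitable values of $S$ lie on a line, on two cones of revolution, or on the bounded algebraic set $4\la S,S+f\ra^2=|S|^2|S+f|^2$. None of these contains a plane, so Fubini's theorem proves the claim.
\end{proof}

Join the leaves of these trees along the doubled edges. We get a trivalent graph with positive weights $w_{vv'}$, the lengths of the forces. Draw the tree of $p$ in $T_pG$, and let $\eta_v$ be the position of its node $v$. Choose one list $(t_i)_{i\in\Z/h\Z}$ that contains the lists of Lemma~\ref{lem:wide} for all the nodes. Its length $h\ge2$ can be as large as we like.

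We define a framework with vertices $(v,i)$, placed at $\exp_p(\delta\eta_v)$, and two sets of weights.
\begin{itemize}
\item If $v$ and $v'$ are adjacent, join $(v,i)$ to $(v',j)$ with weight $t_{i+j}w_{vv'}$.
\item Join any two vertices that lie over adjacent vertices of $\Gamma$. For $\delta=0$ these edges alone form a taut framework $\Gamma'$. Indeed, an expanding motion is trivial on any selection of one vertex over each $p$, and an element of $\kk$ is determined by one of its values. For the same reason, $\Gamma'$ stays taut when any one vertex is deleted. Add to the weights $\eps$ times a fixed positive stress of $\Gamma'$.
\end{itemize}
The loads are $O(\delta)$. By Lemma~\ref{lem:frame}, a correction of size $O(\delta)$ on $\Gamma'$ turns the weights into a stress, which is positive for $\delta\ll\eps$. The framework is rigid, and remains so when a vertex is deleted.

For $\delta\ll\eps\ll1$, the forces at $(v,i)$ consist of a small perturbation of a family $(t_lf_j)_{l,j}$ and of some further small vectors. Take the tree of Lemma~\ref{lem:wide} and attach each small vector to an edge whose force is transverse to it. This proves item 1.

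Item 2 holds after a small generic displacement of the vertices, the stress being corrected by Lemma~\ref{lem:frame}. Item 3 is an open and dense condition on families with sum zero. Any such family close to the forces at a vertex $p$ can be realized: we move the neighbors of $p$ to obtain the directions, we set the weights of the edges at $p$, and we correct the other weights using the rigidity of the framework without $p$. All the conditions are open, so we can treat the vertices one after the other.
\end{proof}

\subsection{Opening the vertices}

\begin{proof}[Proof of Proposition~\ref{prop:net}]
Take a framework given by Lemma~\ref{lem:prepared}, with weights $w_e$ and lengths $l_e$. It is connected because it is rigid. Draw the wide tree of each vertex $p$ in $T_pG$, with a base node at the origin.

For generic lengths the drawing is embedded. To see this, consider two nonadjacent edges and the first edge of the path that joins them. By item 3, these three edges have independent forces. So the lines that carry the first two meet for at most one value of the length of the third.

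We now insert these trees at scale $\delta$. The unknowns are the positions of the vertices other than a fixed $p_0$, and momenta $\mu_e=-\mu_{\bar e}$ for the oriented edges of the framework. Put the base node at $p$ and orient the tree away from it. Give each inner edge the sum $\mu$ of the momenta of the leaves it points towards, and trace it as an integral curve of $V_\mu$, with $\delta$ times its chosen length. Let $q_e$ be the resulting position of the node that carries the leaf $e$. It depends smoothly on the unknowns and on $\delta$, and it equals $p$ for $\delta=0$. For a constant $M$, we impose
\begin{gather*}
\mu_e=\text{momentum of }\big(w_e+M(d(q_e,q_{\bar e})-l_e)\big)\,u_{q_eq_{\bar e}},\\
\sum_{e\text{ leaves }p}\mu_e=0\qquad(p\ne p_0).
\end{gather*}
The last equation then holds at $p_0$ too.

For $\delta=0$, the first equations determine the $\mu_e$. The others say that the vertices form a critical point of
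$$
\sum_e w_ed_e+\frac M2(d_e-l_e)^2,
$$
where $d_e$ is the length of $e$. The given framework is such a point. By rigidity, the Hessian there is positive definite for large $M$. So the implicit function theorem gives a solution for small $\delta>0$. It is a connected trivalent framework with a positive stress, and its angles tend to those of the wide trees.

Suppose that two nonadjacent edges meet, for a sequence $\delta\to0$. By item 2, the intersection points tend to a vertex $p$. They stay within $O(\delta)$ of its base node, since the long edges leave it in distinct directions. Rescaling by $1/\delta$ contradicts the embeddedness of the drawn tree. So we have a wide net.

It remains to check stability. Suppose that for a sequence $\delta\to0$ there are motions $X$ with $\max|X|=1$ that vanish at $p_0$, satisfy $s(X)=0$ on all edges, and make the Hessian of $\ell_w$ nonpositive. A long edge contributes $O(1)$ to this Hessian. A short edge $qq'$ contributes
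$$
w_{qq'}\frac{|X(q)-X(q')|^2}{d(q,q')}+O(1),
$$
where the vectors are compared by parallel transport. So $X$ becomes constant on each tree. In the limit we get a nonzero motion of the rigid framework that vanishes at $p_0$ and preserves all lengths, which is impossible.
\end{proof}

\section{From the net to a packing}\label{sec:pack}

\begin{proof}[Proof of Proposition~\ref{prop:pack}]
Orient the edges of the net, let $l_e$ be their lengths, and fix the position of the distinguished vertex $v_0$. Let $\Phi^s_\mu$ be the flow of $V_\mu$. In the unknowns $\lambda$, $(p_v)_{v\ne v_0}$ and $(\mu_e)$, consider the system
\begin{equation}\label{eq:limit}
\Phi_{\mu_e}^{\lambda l_e}(p_v)=p_{v'}\ \ (e=vv'),\qquad\sum_{e\ni v}\pm\mu_e=0\ \ (v\ne v_0),\qquad\mu_{e_0}(Y_0)=1 .
\end{equation}
For a suitable $Y_0$, the net solves it with $\lambda=1$.

This solution is nondegenerate. Near it, the first equation says that $d_e=\lambda l_e$ and that $\mu_e$ is the momentum of $w_eu_{p_vp_{v'}}$ for some $w_e>0$. So an element of the kernel gives $(\dot\lambda,\dot p,\dot w)$ with
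$$
s_e(\dot p)=\dot\lambda\,l_e,\qquad\operatorname{Hess}\ell_w(\dot p,\cdot)+\sum\dot w_es_e=0 .
$$
Since $\sum w_es_e=0$, we get $\dot\lambda=0$. Evaluating the second equation on $\dot p$ and using stability, we get $\dot p=0$. So $\dot w$ is a stress. The net is connected and its three edges at a vertex span a plane, so $\dot w$ is a multiple of $w$. The normalization gives $\dot w=0$.

Now take $r_*$ small, subdivide each edge $e$ into $k_e=\lfloor l_e/2r_*\rfloor$ edges, and write $r=\lambda r_*$. In the system \eqref{eq:P1}--\eqref{eq:P3} for this graph, \eqref{eq:P2} makes the momentum constant along each $e$. Then \eqref{eq:P1} determines each contact point and each center from the preceding center. By \eqref{eq:centers}, the map from one center to the next is
$$
\Psi_{r,\mu}=g_r^+(\cdot,\mu)\circ g_r^-(\cdot,\mu)^{-1}=\mathrm{id}+2rV_\mu+O(r^2).
$$
Eliminating these variables leaves \eqref{eq:limit}, with $\Phi_{\mu_e}^{\lambda l_e}$ replaced by the iterate $(\Psi_{\lambda r_*,\mu_e})^{k_e}$. This is a smooth consistent one-step scheme for the flow. So the iterate converges to $\Phi_{\mu_e}^{\lambda l_e}$ as $r_*\to0$, in $C^1$ with respect to $(p,\mu,\lambda)$. For small $r_*$ we therefore get a nondegenerate solution close to the net.

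Consecutive balls are strictly convex and tangent, so they meet only at their contact point. The net is embedded, and its angles exceed $60^\circ$. Hence there is $\eta>0$ such that, for small $r_*$, nonadjacent centers are at distance at least $(2+\eta)r$. The corresponding balls are disjoint.
\end{proof}

\section{The gluing of the spheres}\label{sec:glue}

This section proves Proposition~\ref{prop:glue}. The method is that of Kapouleas \cite{Ka,Ka2}: we solve the equation modulo a finite dimensional space and then adjust the parameters. See also R.~Mazzeo, F.~Pacard and D.~Pollack \cite{MPP} for connected sums through a catenoid.

The packing $\mathbf x_0$ is fixed, and constants may depend on it. The parameter $\mathbf x$ ranges over a small ball around $\mathbf x_0$, and $H=1/r$. The symbol $o(1)$ refers to $\eps\to0$, uniformly in $\mathbf x$.

\subsection{The approximate solution}

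For each contact $c$, take normal coordinates $(y,\sigma)\in\R^m\times\R$ at $q_c$, with $\partial_\sigma=V_{\mu_c}(q_c)$ at the origin, depending smoothly on $\mathbf x$. Put $\varrho=|y|$. For a small fixed $\rho_1$, the cylinders $\{\varrho<3\rho_1,\ |\sigma|<\rho_1\}$ are disjoint. Each one meets the spheres $g_iS_r$ in two graphs $\sigma=\pm h_c^\pm(y)$, where the functions $h_c^\pm$ are uniformly convex.

Let $A_c^\pm(\mathbf x)$ be the Taylor polynomial of degree one of $h_c^\pm$ at $0$, and let $A(\mathbf x)$ be the collection of these affine functions. Equation \eqref{eq:P1} is equivalent to $A(\mathbf x)=0$. Moreover $A_c^\pm$ is a local diffeomorphism as a function of the center of the corresponding sphere, because this is so for round spheres in $\R^n$. Thus the map
$$
\cF(\mathbf x)=\Big(A(\mathbf x),\ \big(\textstyle\sum_{c\ni i}\pm\mu_c\big)_{i\ne i_0},\ \mu_{c_0}(Y_0)-1\Big)
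$$
vanishes at $\mathbf x_0$ and has an invertible differential there.

The catenoid of waist $1$ in $\R^{m+1}$ is $\sigma=\pm\kappa(\varrho)$, where $\kappa(1)=0$ and $\kappa'=(\varrho^{2m-2}-1)^{-1/2}$. Since $m\ge3$, $\kappa$ is bounded. Put
$$
\eps_c=\eps\,|\xi_{\mu_c}(q_c)|^{1/(m-1)},\qquad\kappa_c=\eps_c\,\kappa(\varrho/\eps_c).
$$
Let $\chi$ be a cutoff function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_1=\chi(\varrho/\rho_1)$ and $\chi_0=\chi(\varrho/\eps^{2/3})$. We define a closed hypersurface $\Sigma_{\mathbf x}$ by replacing the two graphs at each contact by
\begin{equation}\label{eq:approx}
\sigma=\pm\Big(\chi_1\kappa_c+(1-\chi_0)\big(h_c^\pm-\chi_1A_c^\pm(\mathbf x)\big)\Big),\qquad\varrho\ge\eps_c .
\end{equation}

Extend $\varrho$ to a smooth positive function on $\Sigma_{\mathbf x}$, independent of $\eps$ away from the contacts. Let $\|f\|_{k,\delta}$ be the $C^{k,\alpha}$ norm of $\varrho^{-\delta}f$ for the induced metric divided by $\varrho^2$. We use the same norms on the punctured spheres and on the catenoids.

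Let $J$ be the linearized mean curvature operator. For a collection $A$ of affine functions, let $\phi(A)$ be the normal component of $\pm\chi_1A_c^\pm\partial_\sigma$ on the spheres. The function $J\phi(A)$ is smooth there. We transfer it to $\Sigma_{\mathbf x}$ by the coordinate $y$ and put $K(A)=(1-\chi_0)J\phi(A)$.

\begin{lem}\label{lem:error}
The function $E=H_{\Sigma_{\mathbf x}}-H+K(A(\mathbf x))$ satisfies
$$
\|E\|_{0,-1/2}\le C\big(|A(\mathbf x)|^2+\eps^{1/3}\big).
$$
\end{lem}

\begin{proof}
The estimates below hold together with their scaled derivatives. For $\varrho\le\eps^{2/3}$, the hypersurface is a Euclidean catenoid with curvature $O(1/\varrho)$. The metric is Euclidean up to $O(\varrho^2)$ there, so $E$ is bounded. For $\eps^{2/3}\le\varrho\le2\eps^{2/3}$, we have $h_c^\pm-A_c^\pm=O(\varrho^2)$ and $\nabla^2\kappa_c=O(\eps^2\varrho^{-3})=O(1)$, so $E$ is bounded again. These two regions contribute $O(\eps^{1/3})$ to the norm.

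For $\varrho\ge2\eps^{2/3}$, the term $-\chi_1A^\pm_c$ changes the mean curvature of the sphere by $-K(A(\mathbf x))+O(|A(\mathbf x)|^2)$. The term $\chi_1\kappa_c$ changes it by $O(\eps+\eps^2\varrho^{-3})$, and $\eps^2\varrho^{-5/2}\le\eps^{1/3}$.
\end{proof}

\subsection{The linearized equation}

Let $\psi\ge0$ be a smooth function supported outside the cylinders and nonzero on each sphere. For $Y=(Y_i)$ with $Y_i\in\kk$, let $K'(Y)$ be the function equal to $\psi\la Y_i,N\ra$ on the $i$-th sphere.

\begin{lem}\label{lem:linear}
For $\eps$ and $|\mathbf x-\mathbf x_0|$ small, there is a linear map $f\mapsto(u,A',Y)$ such that, on $\Sigma_{\mathbf x}$,
$$
Ju=f+K(A')+K'(Y),\qquad\|u\|_{2,3/2}+|A'|+|Y|\le C\|f\|_{0,-1/2}.
$$
\end{lem}

\begin{proof}
We solve the equation on the two models first. We use the standard theory of weighted spaces \cite{LMc,MPP}, which applies because $3/2$ is not an indicial root of the Laplacian of $\R^m$.

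On the spheres, Lemma~\ref{lem:sphere} allows us to choose $Y$ so that $f+K'(Y)$ is orthogonal to the kernel of $J$. Solve $J\hat u=f+K'(Y)$ with $\hat u$ orthogonal to this kernel. Near each puncture, $\hat u$ is an affine function of $y$ plus a term of finite norm $\|\cdot\|_{2,3/2}$. So there is a unique $A'$ for which $u=\hat u+\phi(A')$ satisfies the required bound.

On the catenoid, $J$ is Fredholm between the spaces of weights $3/2$ and $-1/2$. Its cokernel consists of the Jacobi fields that are $O(\varrho^{1/2-m})$. Decompose such a field into spherical harmonics. The component of degree $0$ vanishes, since the nonzero solutions of its equation behave like $1$ or $\varrho^{2-m}$ at an end. The horizontal translations give the positive solution $\varrho^{1-m}$ of the equation of degree $1$. The quotient of a component of degree at least $1$ by this solution tends to $0$ at both ends, so it vanishes by the maximum principle. Hence $J$ has a bounded right inverse. Its norm is unchanged by scaling the catenoid.

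On $\Sigma_{\mathbf x}$, write $f=f_1+f_2$ with $f_1=\chi(\varrho/\sqrt\eps)f$. Solve for $f_1$ on the catenoids and for $f_2$ on the spheres. Cut off the first solution between $\varrho=2\sqrt\eps$ and $\varrho=\eps^{1/4}$, and the second between $\varrho=\sqrt\eps$ and $\varrho=\eps^{3/4}$. Then add them. We take the cutoffs to be functions of $\log\varrho/\log\eps$, so the commutators have norm $O(1/|\log\eps|)$.

For $\varrho\le\eps^{1/4}$, the operator $J$ differs from that of the catenoid by $o(1)$ in norm. For $\varrho\ge\eps^{3/4}$, it differs from that of the spheres by $O(|A(\mathbf x)|)+o(1)$. Cutting off $J\phi(A')$ costs $o(1)|A'|$. So we have solved the equation up to an error of norm at most $\frac12\|f\|_{0,-1/2}$, and a Neumann series finishes the proof.
\end{proof}

The mean curvature of the normal graph of $u$ is $H_u=H_{\Sigma_{\mathbf x}}+Ju+Q(u)$. At the scale $\varrho$ the geometry of $\Sigma_{\mathbf x}$ is uniformly bounded, and $u/\varrho$ has size $\varrho^{1/2}\|u\|_{2,3/2}$. So, for small $u$ and $u'$,
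$$
\|Q(u)-Q(u')\|_{0,-1/2}\le C\big(\|u\|_{2,3/2}+\|u'\|_{2,3/2}\big)\|u-u'\|_{2,3/2}.
$$
We apply Lemma~\ref{lem:linear} to $f=-E-Q(u)$. The contraction principle and Lemma~\ref{lem:error} give $(u,A',Y)$ with
\begin{gather}
H_u-H=K\big(A'-A(\mathbf x)\big)+K'(Y),\label{eq:modulo}\\
\|u\|_{2,3/2}+|A'|+|Y|\le C\big(|A(\mathbf x)|^2+\eps^{1/3}\big).\label{eq:bound}
\end{gather}
For fixed $\eps$, the hypersurfaces $\Sigma_{\mathbf x}$, the cutoffs and the model solutions depend continuously on $\mathbf x$. By the uniqueness of the fixed point and the Arzel\`a--Ascoli theorem, so do $A'$, $Y$ and $u$, the latter in $C^2$.

\subsection{Balancing and embeddedness}

At the waist of the neck $c$ we have $u=O(\eps^{3/2})$ and $\nabla u=O(\eps^{1/2})$. The second integral on the right of \eqref{eq:flux} is $O(\eps^m)$ for a small disk spanning the waist. By the choice of $\eps_c$, the flux of the graph of $u$ through this waist, in the direction of $c$, is therefore
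$$
|\S^{m-1}|\,\eps^{m-1}\tilde\mu_c,\qquad\text{with }\tilde\mu_c=\mu_c+o(1).
$$
Consider the continuous map
$$
\cF_\eps(\mathbf x)=\Big(A(\mathbf x)-A',\ \big(\textstyle\sum_{c\ni i}\pm\tilde\mu_c\big)_{i\ne i_0},\ \mu_{c_0}(Y_0)-1\Big).
$$
By \eqref{eq:bound}, $\cF_\eps(\mathbf x)=d\cF(\mathbf x_0)(\mathbf x-\mathbf x_0)+O(|\mathbf x-\mathbf x_0|^2)+o(1)$. Brouwer's theorem gives, for small $\eps$, a zero $\mathbf x_\eps$ of $\cF_\eps$, and $\mathbf x_\eps\to\mathbf x_0$. Let $\Sigma$ be the corresponding graph.

\begin{claim}
The hypersurface $\Sigma$ has constant mean curvature $H$.
\end{claim}

\begin{proof}
Since $A'=A(\mathbf x_\eps)$, equation \eqref{eq:modulo} reads $H_\Sigma-H=K'(Y)$. Cut $\Sigma$ along the waists and let $\Sigma_i$ be the piece near the $i$-th sphere. Its fluxes add up to zero for $i\ne i_0$, and hence for $i_0$ too. So \eqref{eq:flux} gives
$$
\int_{\Sigma_i}K'(Y)\,\la Y_i,N_\Sigma\ra=0 .
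$$
As $u$ is small in $C^1$, this integral is at least $C^{-1}|Y_i|^2$. Thus $Y=0$.
\end{proof}

\begin{claim}
For small $\eps$, the hypersurface $\Sigma$ is embedded.
\end{claim}

\begin{proof}
From $A'=A(\mathbf x_\eps)\to0$ and \eqref{eq:bound} we get $\|u\|_{2,3/2}\le C\eps^{1/3}$. Away from the contacts, $\Sigma$ converges in $C^1$ to disjoint pieces of the spheres of the packing. Near each waist, after rescaling by $1/\eps_c$, it converges in $C^1$ to the catenoid.

In the remaining region $2\eps_c\le\varrho\le\rho_1$, both sheets stay graphs over the variable $y$. By the convexity of $h_c^\pm$, the two sheets \eqref{eq:approx} are separated by at least $C^{-1}(\eps+\varrho^2)$. On the other hand, Young's inequality gives
$$
|u|\le C\eps^{1/3}\varrho^{3/2}\le C\eps^{1/12}(\eps+\varrho^2).
$$
So the sheets remain disjoint.
\end{proof}

By construction, $\Sigma$ is the connected sum of the spheres along their contacts, and its mean curvature tends to that of the packing as $\eps\to0$. This proves Proposition~\ref{prop:glue} and completes the proof of Theorem~\ref{th:main}.

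\end{document}
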